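\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{notation}[thm]{Notation}

\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Burgers turbulence with two-sided jumps]{Markovian structure and regular points of Burgers turbulence with two-sided jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of the Lagrangian regular points of the inviscid Burgers equation when the initial velocity is a centered stable L\'evy process of index $\alpha\in(1,2]$ and arbitrary positivity parameter $\rho$. It is the positive part of $(\alpha\rho+2\rho-1)/(1+\alpha\rho)$. When $\rho<1/(\alpha+2)$, each bounded interval contains only finitely many shocks. The same holds for centered L\'evy processes which are only stable in the small scale limit. We also show that, for every centered L\'evy initial velocity, the solution is a Markov process in space once an overshoot is added to its state.
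\end{abstract}
\maketitle

\section{Introduction}

The Burgers equation $\partial_tu+u\,\partial_xu=0$ with random initial velocity $u_0$ has been much studied since the work of Sinai \cite{sinai} and She, Aurell and Frisch \cite{saf}. Its solution is read off from a convex minorant, whose faces are the shocks and whose exposed points are the \emph{Lagrangian regular points}, that is the initial positions of the particles which have not yet collided. Sinai showed that this set has Hausdorff dimension $1/2$ when $u_0$ is a Brownian motion. The fractional Brownian case was treated by Molchan \cite{molchan}.

Janicki and Woyczynski \cite{jw} conjectured that the dimension is $1/\alpha$ when $u_0$ is a stable process of index $\alpha>1$. Bertoin \cite{bertoin} proved this for processes with no positive jumps, by showing that the inverse Lagrangian map is then a subordinator; see also Carraro and Duchon \cite{cd}. Simon \cite{simon} showed that the conjecture fails when there are positive jumps and $\alpha$ is close to $1$. The dimension is expected to be governed by a persistence exponent of the integrated process, as discussed in \cite{mk,simon,as}, and that exponent was computed by Profeta and Simon \cite{ps}. But to our knowledge the dimension has not been found for any stable law with positive jumps. Such jumps create rarefaction waves, and they are also excluded from the Markov closure theorems of \cite{bertoin,ms,kr} for initial velocities of this kind. In this paper we find the dimension for all values of the parameters, and we give a closure theorem which allows jumps of both signs.

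We follow the approach of Ouaki and Pitman \cite{op} to the concave majorant of Brownian motion, which builds on Groeneboom \cite{gro}. They study the majorant both at a fixed position and at a fixed slope, split the path where it touches a supporting line, and recover a Markov property by adding one coordinate to the state. Their coordinate is the next vertex. Ours is the amount by which the derivative of the path overshoots the slope of the supporting line. A single function $h$ of this overshoot enters the transition kernel and determines the dimension.

\begin{notation}
Let $u_0$ vanish on $(-\infty,0)$ and be a L\'evy process on $[0,\infty)$ with $\bE|u_0(1)|<\infty$ and $\bE u_0(1)=0$. Fix $t>0$ and set
\[
Z_a:=a+tu_0(a),\qquad Y_a:=\int_0^aZ_b\,db,\qquad a\ge0 .
\]
So $Z$ is a L\'evy process with $\bE Z_1=1$. Its L\'evy measure is denoted by $\nu$. We write $\bP_r$ for its law when it is started from $r$, and $\bP:=\bP_0$.

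Call $(a,x)$ a \emph{supporting pair} if $a$ minimizes $b\mapsto Y_b-xb$ on $[0,\infty)$. The supporting pairs form a closed set. If $(a,x)$ and $(a',x')$ are supporting and $x<x'$, then $a\le a'$, so the minimizer is unique for all but countably many $x$. Comparing one-sided derivatives gives
\begin{equation}\label{sandwich}
Z_{a-}\le x\le Z_a\qquad\text{for every supporting pair with }a>0 .
\end{equation}
For $x\ge0$ let $A(x)$ be the largest minimizer. By the Hopf--Lax formula, the entropy solution is $u(x,t)=(x-A(x))/t$, and its shocks are the jumps of $A$. A \emph{rarefaction interval} is a maximal interval of positive length on which $A$ is constant. Define the overshoot
\[
R(x):=Z_{A(x)}-x\ \ge0 .
\]
If $R(x)>0$, then $Y_b-xb$ exceeds its minimum by at least a positive multiple of $b-A(x)$ for all $b>A(x)$, so $x$ lies in a rarefaction interval. The sets of Lagrangian and Eulerian regular points are
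\begin{align*}
\cL&:=\{A(x):x\ge0\text{ has a unique minimizer}\},\\
\cE&:=\{x\ge0:x\text{ has a unique minimizer and }R(x)=0\}.
\end{align*}
Finally, for $r>0$ put
\[
h(r):=\bP[\,ra+Y_a>0\text{ for all }a>0\,].
\]
Since $Z$ drifts to $+\infty$, we have $h(r)\ge\bP[\inf Z>-r]>0$.
\end{notation}

\subsection{Fixed slope analysis}
Our first result needs no further assumption on $u_0$. For $x\ge0$ let $T(x):=\inf\{a\ge0:Z_a>x\}$. Under $\bP_r$, let $\Pi_x(r;\cdot)$ be the law of $(T(x),Z_{T(x)}-x)$ and let $K(r;\cdot)$ be the law of $(A(0),R(0))$. Two such kernels are composed by starting the second from the overshoot produced by the first, and adding the first coordinates.

\begin{thm}\label{markov}
There are laws $\bP_r^\uparrow$, $r\ge0$, with
\[
\bP_r^\uparrow=\bP_r[\ \cdot\mid Y_a>0\text{ for all }a>0]\qquad\text{for }r>0,
\]
which have the following properties.
\begin{itemize}
\item[(i)] For $r,x\ge0$, under $\bP_r$ and given the path of $Z$ on $[0,A(x)]$, the process $(Z_{A(x)+b}-x)_{b\ge0}$ has law $\bP^\uparrow_{R(x)}$. The process $(A(x),R(x))_{x\ge0}$ is a time-homogeneous Markov process, additive in its first coordinate. Its transition kernel $Q_x(r;\cdot)$ is the law of $(A(x),R(x))$ under $\bP_r^\uparrow$.
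\item[(ii)] Let $f(a,r')\ge0$ vanish for $r'\le0$, and put $F(a,r'):=h(r')f(a,r')$ for $r'>0$ and $F(a,r'):=0$ otherwise. For $r,x>0$,
\[
h(r)\int f\,dQ_x(r;\cdot)=F(0,r-x)+\int_0^\infty\bE_r\Big[\ind_{D(a,x)}\int F(a,Z_a+j-x)\,\nu(dj)\Big]da,
\]
where $D(a,x):=\{Y_b>0\text{ and }Y_b-xb\ge Y_a-xa\text{ for all }b\in(0,a]\}$.
\item[(iii)] The kernels are intertwined with those of the first passage process:
\[
KQ_x=\Pi_xK\qquad\text{for all }x\ge0 .
\]
\end{itemize}
\end{thm}

\begin{remark}
If there are no positive jumps and $Z_0=0$, both overshoots vanish identically. Cancelling the Laplace transform of $A(0)$ in (iii) then shows that $A-A(0)$ has the law of the subordinator $T$, which is Bertoin's theorem. Splitting at $A(x)$ and comparing it with $T(x)$ are ideas from his paper \cite{bertoin}.
\end{remark}

\subsection{Fixed position analysis}
We now assume that
\begin{equation}\tag{H}
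a^{-1/\alpha}Z_a\ \text{ converges in law to }L_1\text{ as }a\downarrow0,
\end{equation}
where $L$ is a non-deterministic strictly $\alpha$-stable L\'evy process with $1\le\alpha\le2$. Put
\[
\rho:=\bP[L_1>0],\qquad \theta:=\frac{1-\rho}{1+\alpha\rho},\qquad d:=(1-2\theta)_+=\Big(\frac{\alpha\rho+2\rho-1}{1+\alpha\rho}\Big)_+ .
\]
Recall that $0<\rho<1$ and $\alpha\rho\le1$, with equality exactly when $L$ has no positive jumps. If $u_0$ is itself $\alpha$-stable with $\alpha>1$, then (H) holds with $L=tu_0$. Here is our main result.

\begin{thm}\label{main}
Under \textup{(H)}, the following hold almost surely.
\begin{itemize}
\item[(i)] $\dim_H\cL=d$ and $\dim_H\cE=\alpha d$.
\item[(ii)] If $\rho<1/(\alpha+2)$, then $\cE$ is empty and $A$ takes finitely many values on each bounded interval. So the shocks are locally finite, and $u(\cdot,t)$ is linear with slope $1/t$ between them.
\item[(iii)] If $\alpha\rho<1$, then Lebesgue almost every $x\ge0$ lies in a rarefaction interval.
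\end{itemize}
\end{thm}

\begin{remark}
For stable $u_0$ with $1<\alpha<2$, the dimension of $\cL$ is
\[
\frac1\alpha,\qquad\frac{\alpha}{\alpha+2},\qquad\Big(1-\frac2{\alpha^2}\Big)_+
\]
in the spectrally negative, symmetric and spectrally positive cases respectively. It is less than $1/\alpha$ whenever there are positive jumps, so the conjecture of \cite{jw} holds only in the case treated by Bertoin. The phase (ii) occurs for some $\rho$ exactly when $\alpha<\sqrt2$.

For $\alpha=1$ the dimension depends on time. Suppose that $u_0(a)/a$ converges to a standard Cauchy variable, as for a suitably scaled symmetric normal inverse Gaussian process. Then $\rho=\frac12+\frac1\pi\arctan\frac1t$, and $d=(3\rho-1)/(1+\rho)$ decreases continuously from $1$ to $1/3$ as $t$ goes from $0$ to $\infty$.
\end{remark}

The function $h$ also gives the size distribution of the rarefaction intervals. This is simplest to state for the \emph{two-sided model}, in which $u_0$ is a L\'evy process indexed by $\bR$ and minimizers are taken over $\bR$.

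\begin{prop}\label{fans}
In the two-sided model, the mean number of rarefaction intervals longer than $\ell$ on which the value of $A$ lies in $[0,1]$ is
\[
N(\ell)=\int_{(0,\infty)}\bP[M+M'<j-\ell]\,\nu(dj),
\]
where $M$ and $M'$ are independent and non-negative with $\bP[M<r]=\bP[M'<r]=h(r)$. If $u_0$ is stable with $1<\alpha<2$ and has positive jumps, then $N(\ell)=\ell^{-\alpha d+o(1)}$ as $\ell\downarrow0$.
\end{prop}

\section{Fixed slope analysis}

We first recall the last exit decomposition of a Markov process.

\begin{thm}[\cite{gs,mai}]\label{lastexit}
Let $X$ be a Feller process and let $C$ be a closed set such that $\{a:X_a\in C\}$ is closed. Put $\Lambda:=\sup\{a>0:X_a\in C\}$, with $\sup\emptyset=0$. There is a kernel $k$, not depending on the initial state, such that on $\{\Lambda<\infty\}$ the conditional law of $X_{\Lambda+\cdot}$ given the path on $[0,\Lambda]$ is $k(X_\Lambda,\cdot)$. If $\Lambda=0$ has positive probability from the initial state $w$, then $k(w,\cdot)$ is the law of $X$ started at $w$ and conditioned on $\Lambda=0$.
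\end{thm}

\begin{proof}[Proof of Theorem \ref{markov}]
Fix $x\ge0$ and let
\[
W_a:=(Y_a-xa)-\min_{b\le a}(Y_b-xb).
\]
The pair $(W,Z-x)$ is a Feller process on $[0,\infty)\times\bR$. Under $\bP_r$ it starts from $(0,r-x)$, and its semigroup does not depend on $x$. The last zero of the continuous process $W$ is $A(x)$, and the state at that time is $(0,R(x))$. Apply Theorem \ref{lastexit} with $C=\{0\}\times\bR$, and let $\bP_r^\uparrow$ be the law of the second coordinate under $k((0,r),\cdot)$. For $r>0$ this is the stated conditional law, because $h(r)>0$. We obtain the first assertion of (i).

For $y\le x$ we have $A(y)\le A(x)$, so $(A(y),R(y))$ is a function of the path on $[0,A(x)]$. For $y\ge0$ we have $A(x+y)\ge A(x)$, so $(A(x+y)-A(x),R(x+y))$ is the pair $(A(y),R(y))$ computed from the path $Z_{A(x)+\cdot}-x$. This proves (i).

For (ii), we compute under $\bP_r$ on the event $\{Y_a>0\text{ for all }a>0\}$, which has probability $h(r)$. When $x<r$, the event $\{A(x)=0\}$ is contained in it and has probability $h(r-x)$. This gives the first term. If $A(x)=a>0$ and $R(x)>0$, then $a$ is a jump time of $Z$ by \eqref{sandwich}. Moreover, $A(x)=a$ and $Y$ is positive on $(0,\infty)$ if and only if $D(a,x)$ holds and
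\[
\int_a^{a+b}(Z_c-x)\,dc>0\qquad\text{for all }b>0 .
\]
By the strong Markov property at the jump times, the last condition contributes the factor $h(Z_a-x)$. Since $a\mapsto\ind_{D(a,x)}$ is predictable, the compensation formula gives the second term.

For (iii), note that $b\mapsto Y_b-xb$ is non-increasing on $[0,T(x)]$. Hence $A(x)\ge T(x)$, and $(A(x)-T(x),R(x))$ is the pair $(A(0),R(0))$ computed from $Z_{T(x)+\cdot}-x$. By the strong Markov property, $(A(x),R(x))$ has law $\Pi_xK(r;\cdot)$ under $\bP_r$. By (i), its law is also $KQ_x(r;\cdot)$.
\end{proof}

\section{Fixed position analysis}

In this section (H) is in force, except in the first part of the proof of Proposition \ref{fans}. We write
\[
\chi:=\alpha\theta\in(0,\alpha),\qquad\text{so that}\qquad \alpha d=(\alpha-2\chi)_+ .
\]
A direct computation gives
\begin{equation}\label{lessone}
\alpha-2\chi=1-\frac{(\alpha+1)(1-\alpha\rho)}{1+\alpha\rho}\le1 .
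\end{equation}
The letters $c$ and $C$ denote positive constants which may change from line to line. We will use the following theorem of Profeta and Simon, which is their Theorem A applied to $-L$.

\begin{thm}[\cite{ps}]\label{ps}
If $y>0$, or if $y=0$ and $z>0$, then
\[
\bP\Big[y+za+\int_0^aL_b\,db>0\text{ for all }a\in(0,T]\Big]=T^{-\theta+o(1)}\qquad\text{as }T\to\infty .
\]
\end{thm}

This does not apply directly to $Z$, which has a drift and need not be self-similar. Our first task is to transfer it to the function $h$. For $r>0$ and $0<\delta\le\infty$ put
\begin{align*}
g(r,\delta)&:=\bP[\,ra+Y_a>0\text{ for all }0<a\le\delta\,],\\
p(r,\delta)&:=\bP[\,r^{1+\alpha}+ra+Y_a\ge0\text{ for all }0\le a\le\delta\,].
\end{align*}
Thus $h(r)=g(r,\infty)$, and we write $p(r):=p(r,\infty)\ge h(r)$. Since $Z$ is a L\'evy process, (H) implies
\begin{equation}\label{fclt}
(Z_{r^\alpha a}/r)_{a\ge0}\Longrightarrow L\qquad\text{as }r\downarrow0
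\end{equation}
in the Skorokhod topology \cite[Theorem 15.17]{kal}.

\begin{lem}\label{basic}
For $\delta,v\in(0,1]$ and $r>0$:
\begin{itemize}
\item[(a)] $\bP[\sup_{a\le\delta}|Z_a|>v]\le C\delta v^{-\alpha}$;
\item[(b)] $Z_\delta$ has a density bounded by $C\delta^{-1/\alpha}$;
\item[(c)] $\bP[Z_\delta\ge2\delta^{1/\alpha}]\ge c$;
\item[(d)] $h(r)\ge c\,g(r,\delta)\,h(\delta^{1/\alpha})$ and $p(r)\ge c\,p(r,\delta)\,h(\delta^{1/\alpha})$.
\end{itemize}
\end{lem}

\begin{proof}
The processes in \eqref{fclt} with $0<r\le1$ form a tight family. So there is $\kappa>0$ such that $\bP[\sup_{a\le\kappa v^\alpha}|Z_a|\le v/2]\ge1/2$ for all $v\le1$. Let $q$ be the probability in (a) and let $m:=\lfloor\kappa v^\alpha/\delta\rfloor$. Considering $m$ consecutive intervals of length $\delta$, we get $(1-q)^m\ge1/2$. This gives (a) if $m\ge1$, and (a) is trivial if $m=0$.

Write $\bE e^{i\lambda Z_a}=e^{-a\psi(\lambda)}$. By (H), $\operatorname{Re}\psi(\lambda)\ge c|\lambda|^\alpha$ for large $|\lambda|$, and (b) follows by Fourier inversion. The same bound shows that $Z$ has unbounded variation, so each $Z_\delta$ has support $\bR$ \cite[Theorem 24.10]{sato}. Hence the continuous function $\delta\mapsto\bP[Z_\delta\ge2\delta^{1/\alpha}]$ is positive on $(0,1]$. Its limit at $0$ is $\bP[L_1\ge2]>0$, which proves (c).

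Consider the three variables
\[
\inf_{0<a\le\delta}Y_a/a,\qquad\min_{a\le\delta}(ra+Y_a),\qquad Z_\delta .
\]
Replacing $Z$ by step functions on finer and finer grids exhibits them as almost sure limits of increasing functions of finitely many independent increments. They are therefore associated \cite{epw}. By (c), the event defining $g(r,\delta)$ occurs together with $\{Z_\delta\ge\delta^{1/\alpha}\}$ with probability at least $c\,g(r,\delta)$. Given the path up to $\delta$, the function $ra+Y_a$ then stays positive forever with probability at least $h(\delta^{1/\alpha})$. The same argument applies to $p$.
\end{proof}

\begin{prop}\label{persist}
If $0<\gamma<\chi<\gamma'$, there are constants such that
\[
c\,r^{\gamma'}\le h(r)\le p(r)\le C\,r^{\gamma}\qquad\text{for }0<r\le1 .
\]
\end{prop}

\begin{proof}
We start with the lower bound. For $k>1$ and $kr\le1$, Lemma \ref{basic}(d) gives
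\[
h(r)\ge c_1\,g(r,(kr)^\alpha)\,h(kr),
\]
where $c_1$ does not depend on $k$. The functional $\omega\mapsto\inf_{0<a\le k^\alpha}a^{-1}\int_0^a\omega$ is continuous on the space of c\`adl\`ag paths starting at $0$. So \eqref{fclt} and Theorem \ref{ps} give
\[
\liminf_{r\downarrow0}g(r,(kr)^\alpha)\ge\bP\Big[a+\int_0^aL>0\text{ for all }0<a\le k^\alpha\Big]=k^{-\chi+o(1)}
\]
as $k\to\infty$. We may therefore fix $k$ and then $r_0$ so that $h(r)\ge k^{-\gamma'}h(kr)$ for $r\le r_0$. Since $h$ is positive and non-decreasing, iteration gives the lower bound.

The upper bound needs a moment estimate for $L$ on the survival event. Put
\[
B_k:=\Big\{1+a+\int_0^aL\ge0\text{ for all }a\le k^\alpha\Big\},\qquad S_k:=\sup_{a\le k^\alpha}L_a .
\]
By Theorem \ref{ps}, $\bP[B_k]\le k^{-\chi+o(1)}$. Choose $\kappa>0$ with $\bP[\inf_{a\le\kappa^\alpha}L_a\ge-1]\ge1/2$. After it first exceeds a level $v$, the process $L$ stays non-negative for a further time $(\kappa v)^\alpha$ with conditional probability at least $1/2$. If this happens, and $1+a+\int_0^aL$ was non-negative up to the passage time, then $B_{\kappa v}$ holds. Hence $\bP[B_k,\,S_k>v]\le2\,\bP[B_{\kappa v}]$, and
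\begin{equation}\label{moment}
\bE[(k+S_k)^\gamma;B_k]\le(2k)^\gamma\,\bP[B_k]+C\int_k^\infty v^{\gamma-1}\,\bP[B_{\kappa v}]\,dv\longrightarrow0
\end{equation}
as $k\to\infty$. Fix $k\ge1$ for which the left side is less than $2^{-\gamma}$.

Now let $\delta:=(kr)^\alpha$, let $B$ be the event defining $p(r,\delta)$, and set
\[
r':=2\Big(kr+\sup_{a\le\delta}Z_a\Big)\ \ge2r .
\]
We have $r+Z_\delta\le r'$ and $r^{1+\alpha}+r\delta+Y_\delta\le\delta r'\le(r')^{1+\alpha}$. So the Markov property at $\delta$ gives
\begin{equation}\label{recursion}
p(r)\le\bE[\,p(r');B\,].
\end{equation}
Because $\gamma<\alpha$, Lemma \ref{basic}(a) shows that the variables $r^{-\gamma}(r'\wedge1)^\gamma$ are uniformly integrable as $r\downarrow0$. The event $B$ corresponds under \eqref{fclt} to the closed event $B_k$. Therefore
\[
\limsup_{r\downarrow0}\,r^{-\gamma}\,\bE[(r'\wedge1)^\gamma;B]\le2^\gamma\,\bE[(k+S_k)^\gamma;B_k]<1 .
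\]
Choose $r_0<1$ such that $\bE[(r'\wedge1)^\gamma;B]\le r^\gamma$ for $r\le r_0$. The inequality $p(r)\le r_0^{-\gamma}(r\wedge1)^\gamma$ is trivial for $r\ge r_0$. If it holds for $r\ge2^{-j}r_0$, then \eqref{recursion} and $r'\ge2r$ extend it to $r\ge2^{-j-1}r_0$. So it holds for all $r>0$.
\end{proof}

We prove the two halves of Theorem \ref{main} separately. In both, we cut the path at the ends of a short interval. A line supports $Y$ in that interval only if the two outer pieces stay above it. By the duality lemma, the piece $(Z_a-Z_{(a-b)-})_{0\le b<a}$ seen backwards from a fixed position $a$ has the same law as $Z$ on $[0,a)$. So the two pieces contribute two independent persistence events with the same exponent.

\begin{proof}[Proof of Theorem \ref{main}: upper bounds, \textup{(ii)} and \textup{(iii)}]
Let $\cS$ be the set of supporting pairs $(a,x)$ with $a>0$ and $x\in\{Z_{a-},Z_a\}$. Let $\cS_1$ and $\cS_2$ be its projections on the two coordinates.

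Since $p(0+)=0$, the process $Y$ almost surely takes negative values. Hence $A(x)\ge A(0)>0$ for all $x\ge0$. It follows that $\cE\subset\{R=0\}\subset\cS_2$. By \eqref{sandwich}, every point of $\cL$ is in $\cS_1$ or is one of the countably many jump times of $Z$. Also, every accumulation point $a$ of the range of $A$ is in $\cS_1$. Indeed, if $A(x_n)$ tends to $a$ strictly from one side, then \eqref{sandwich} forces $x_n$ to tend to $Z_a$ or to $Z_{a-}$, and the set of supporting pairs is closed. It thus suffices to show that
\begin{equation}\label{goal}
\dim_H\cS_1\le d,\qquad\dim_H\cS_2\le\alpha d,\qquad\cS=\emptyset\ \text{ if }2\chi>\alpha .
\end{equation}
Here $2\chi>\alpha$ is equivalent to $\rho<1/(\alpha+2)$, and (iii) will follow because $\alpha d<1$ when $\alpha\rho<1$, by \eqref{lessone}.

Fix $0<a_0<1$, and consider only the pairs whose first coordinate is in $(a_0,1/a_0]$. Let $\eps=1/n$ and $\eta:=\eps^{1/\alpha}$. Cover this range by $O(n)$ consecutive intervals $I=(a,a+\eps]$ with $a\ge a_0$. For each of them define
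\begin{align*}
U_I&:=\eta+\sup_{a\le b_1\le b_2\le a+\eps}|Z_{b_2}-Z_{b_1}|,\\
V_I&:=\eta+\sup_{a\le b_1\le b\le b_2\le a+\eps}\min\big(|Z_b-Z_{b_1}|,\,|Z_{b_2}-Z_b|\big).
\end{align*}
By Lemma \ref{basic}(a), $\bP[U_I>v]\le C(\eta/v)^\alpha$ for $v\le1$. If $V_I>\eta+2v$, then $Z$ moves by more than $v$ from $Z_a$ within $I$, and then again by more than $v$ from the point it has reached. By the strong Markov property, $\bP[V_I>v]\le C(\eta/v)^{2\alpha}$ for $v\le1$. So $(U_I\wedge1)/\eta$ has bounded moments of all orders less than $\alpha$, and $(V_I\wedge1)/\eta$ has bounded moments of all orders less than $2\alpha$. H\"older's inequality gives
\begin{equation}\label{holder}
\bE\big[(U_I\wedge1)^\gamma(V_I\wedge1)^{\gamma+s}\big]\le C\eta^{2\gamma+s}\qquad\text{if }\gamma>0,\ s\ge0,\ 3\gamma+s<2\alpha .
\end{equation}

Suppose that $(a_*,x)\in\cS$ with $a_*\in I$, and put
\[
r_-:=\eta+\sup_{a\le b<a_*}|Z_b-x|,\qquad r_+:=\eta+\sup_{a_*\le b\le a+\eps}|Z_b-x| .
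\]
Since $x$ is $Z_{a_*}$ or $Z_{a_*-}$, both numbers are at most $U_I$, and at least one is at most $V_I$. In particular, $x$ is within $V_I$ of $Z_a$ or of $Z_{a+\eps}$. For $b\ge0$, minimality at $a_*$ gives
\[
0\le\int_{a_*}^{a+\eps+b}(Z_c-x)\,dc\le\eps r_++r_+b+\int_0^b(Z_{a+\eps+c}-Z_{a+\eps})\,dc .
\]
Likewise, for $0\le b\le a_0$,
\[
0\le\int_{a-b}^{a_*}(x-Z_c)\,dc\le\eps r_-+r_-b+\int_0^b(Z_a-Z_{a-c})\,dc .
\]
Note that $\eps r_\pm\le r_\pm^{1+\alpha}$. The two integrals on the right are independent of each other and of the increments in $I$. Let $0<\gamma<\chi$. Distinguishing which of $r_\pm$ is at most $V_I$, we find that the conditional probability that $I$ meets $\cS_1$, given the increments in $I$, is at most
\[
2\,p(U_I,a_0)\,p(V_I,a_0)\le C(U_I\wedge1)^\gamma(V_I\wedge1)^\gamma .
\]
The last step uses Lemma \ref{basic}(d) and Proposition \ref{persist}. With \eqref{holder}, this yields
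\begin{equation}\label{cover}
\bE\sum_I(V_I\wedge1)^s\,\ind_{\{I\cap\cS_1\ne\emptyset\}}\le C\eta^{2\gamma+s-\alpha}\qquad\text{if }3\gamma+s<2\alpha .
\end{equation}

If $2\chi>\alpha$, take $s=0$ and $\alpha/2<\gamma<\min(\chi,2\alpha/3)$. The right side of \eqref{cover} tends to $0$, so there is almost surely no pair of $\cS$ in the range considered.

If $2\chi\le\alpha$, take any $s$ with $\alpha-2\chi<s<2\alpha-3\chi$, and then $\gamma$ close to $\chi$. Again the right side tends to $0$, so the sum tends to $0$ almost surely along a subsequence. The intervals $I$ counted in the sum cover the relevant part of $\cS_1$, and $|I|^{s/\alpha}=\eta^s\le(V_I\wedge1)^s$. The relevant part of $\cS_2$ is covered by two intervals of length $2V_I$ for each such $I$. Moreover $\max_IV_I\to0$, because the path is c\`adl\`ag. So these two sets have dimensions at most $s/\alpha$ and $s$. Letting $s\downarrow\alpha-2\chi$ and $a_0\downarrow0$ proves \eqref{goal}.
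\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: lower bounds]
We may assume that $2\chi<\alpha$. Fix $0<s<\alpha-2\chi$ and $\gamma>\chi$ with $2\gamma+s<\alpha$. By \eqref{lessone}, $s<1$. Extend $Z$ to a L\'evy process indexed by $\bR$, and extend $Y$ accordingly. We build a random measure on supporting pairs and bound its energy in both coordinates.

Let $\eps=1/n$ and $\eta=\eps^{1/\alpha}$. For $0\le k<n$, let $G_k$ be the event that $Z_{(k+1)\eps}-Z_{k\eps}\ge2\eta$ and that, for all $b>0$,
\begin{equation}\label{arms}
\eta b+\int_0^b(Z_{k\eps}-Z_{k\eps-c})\,dc>0,\qquad
\eta b+\int_0^b(Z_{(k+1)\eps+c}-Z_{(k+1)\eps})\,dc>0 .
\end{equation}
The three conditions are independent, so Lemma \ref{basic}(c) gives
\begin{equation}\label{first}
c\,h(\eta)^2\le\bP[G_k]\le h(\eta)^2 .
\end{equation}
Put $x_k:=Z_{k\eps}+\eta$. On $G_k$, the value of $Y_b-x_kb$ at any $b$ outside $[k\eps,(k+1)\eps]$ exceeds its value at the nearer endpoint. So this function attains its minimum over $\bR$ in that interval. Let $a_k$ be the smallest minimizer, and define
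\[
\mu_n:=\frac1{n\,h(\eta)^2}\sum_{k=0}^{n-1}\ind_{G_k}\,\delta_{(a_k,x_k)} .
\]
Consider the kernel and the energy
\[
\phi_n\big((a,x),(a',x')\big):=(|a-a'|+\eps)^{-s/\alpha}+(|x-x'|+\eta)^{-s},\qquad J_n:=\iint\phi_n\,d\mu_n\,d\mu_n .
\]
We claim that for all $k$ and $l$,
\begin{equation}\label{second}
\bE\big[\phi_n\big((a_k,x_k),(a_l,x_l)\big);G_k\cap G_l\big]\le C\,h(\eta)^4\Big(\frac{|k-l|+1}{n}\Big)^{-(2\gamma+s)/\alpha}.
\end{equation}
If $|k-l|\le3$, this follows from $\phi_n\le2\eta^{-s}$, \eqref{first} and $h(\eta)\ge c\eta^\gamma$.

Suppose that $l-k\ge4$, and put $\delta:=(l-k)\eps$. On $G_k\cap G_l$, the following four events occur:
\begin{itemize}
\item the first condition in \eqref{arms} for $k$, for all $b$;
\item the second condition for $k$, for $b\le\delta/4$;
\item the first condition for $l$, for $b\le\delta/4$;
\item the second condition for $l$, for all $b$.
\end{itemize}
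They depend on increments over disjoint intervals, so their intersection has probability $h(\eta)^2g(\eta,\delta/4)^2$. None of them involves the interval $[(k+1)\eps+\delta/4,\ l\eps-\delta/4]$, whose length is at least $\delta/4$. The increment over this interval is a summand of $x_l-x_k$. By Lemma \ref{basic}(b) and $s<1$, the conditional expectation of $|x_l-x_k|^{-s}$ given all the increments outside this interval is at most $C\delta^{-s/\alpha}$. Also $|a_l-a_k|+\eps\ge\delta$. Finally, Lemma \ref{basic}(d) and Proposition \ref{persist} give
\[
g(\eta,\delta/4)\le\frac{C\,h(\eta)}{h((\delta/4)^{1/\alpha})}\le C\,h(\eta)\,\delta^{-\gamma/\alpha}.
\]
Together these bounds prove \eqref{second}.

Since $2\gamma+s<\alpha$, summing \eqref{second} gives $\bE J_n\le C$. The total mass $|\mu_n|$ satisfies $|\mu_n|^2\le CJ_n$, and $\bE|\mu_n|\ge c$ by \eqref{first}. By the Paley--Zygmund and Markov inequalities, there are positive constants $c_1,c_2,C_1$ such that
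\[
\bP[\,|\mu_n|\ge c_1,\ J_n\le C_1\,]\ge c_2\qquad\text{for all }n .
\]
Let $F_0$ be the event that $|\mu_n|\ge c_1$ and $J_n\le C_1$ for infinitely many $n$. Then $\bP[F_0]\ge c_2$. All the $\mu_n$ are carried by one random compact set, so on $F_0$ a subsequence converges weakly to a non-zero measure $\mu$. This measure is carried by the closed set of pairs $(a,x)$ such that $a\in[0,1]$ minimizes $Y_b-xb$ over $\bR$. By lower semicontinuity,
\begin{equation}\label{energy}
\iint\big(|a-a'|^{-s/\alpha}+|x-x'|^{-s}\big)\,\mu(da,dx)\,\mu(da',dx')<\infty .
\end{equation}

Let $F_m$ be the event $F_0$ for the process $Z_{m+\cdot}-Z_m$. The pieces of $Z$ over successive unit intervals are independent and identically distributed. By the ergodic theorem, $F_m$ almost surely occurs for infinitely many integers $m>0$. Choose such an $m>A(0)$. We obtain a non-zero measure $\mu$ satisfying \eqref{energy} and carried by supporting pairs with $a\in[m,m+1]$. These pairs have $x>0$, because $a>A(0)$.

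By \eqref{energy}, neither marginal of $\mu$ has an atom. So for $\mu$-almost every $(a,x)$, the process $Z$ is continuous at $a$, and $a$ is the only minimizer on $[0,\infty)$ for the slope $x$. Then $a=A(x)\in\cL$, and $x=Z_a$ by \eqref{sandwich}, so $x\in\cE$. Frostman's energy criterion now gives $\dim_H\cL\ge s/\alpha$ and $\dim_H\cE\ge s$. Letting $s\uparrow\alpha-2\chi$ completes the proof.
\end{proof}

The same two-sided decomposition, made at a jump time, gives the remaining result.

\begin{proof}[Proof of Proposition \ref{fans}]
By \eqref{sandwich}, the value of $A$ on a rarefaction interval is the time $a$ of a positive jump of $Z$, say of size $j$. Put
\[
M:=-\inf_{b>0}\frac1b\int_0^b(Z_{a+c}-Z_a)\,dc,\qquad M':=-\inf_{b>0}\frac1b\int_0^b(Z_{a-}-Z_{a-c})\,dc .
\]
Then $a$ is a minimizer for the slope $x$ if and only if $Z_{a-}+M'\le x\le Z_a-M$. So the jump produces a rarefaction interval longer than $\ell$ exactly when $M+M'<j-\ell$. For fixed $a$, the variables $M$ and $M'$ are independent, they satisfy $\bP[M<r]=\bP[M'<r]=h(r)$, and they are unchanged by inserting a jump at $a$. The formula for $N(\ell)$ follows from the Mecke formula for the Poisson point process of jumps.

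In the stable case, $\nu(dj)=c\,j^{-1-\alpha}dj$ on $(0,\infty)$. The integrand vanishes for $j\le\ell$, and for $j>\ell$ it satisfies
\begin{equation}\label{fanbounds}
h\big((j-\ell)/2\big)^2\le\bP[M+M'<j-\ell]\le h(j)^2 .
\end{equation}
Proposition \ref{persist} now gives $N(\ell)=\ell^{-(\alpha-2\chi)_++o(1)}$.
\end{proof}

\section{The critical line}

Theorem \ref{main} gives the dimension for every stable law of index $\alpha\in(1,2]$. It also decides whether the shocks are locally finite, except on the line $\rho=1/(\alpha+2)$, $1<\alpha\le\sqrt2$. There it shows that $\cL$ and $\cE$ have dimension zero, which leaves room for accumulation points. We expect that there are none, but we have not proved this.

\begin{conjecture}
If $u_0$ is stable with $1<\alpha\le\sqrt2$ and $\rho=1/(\alpha+2)$, then almost surely $A$ takes finitely many values on each bounded interval.
\end{conjecture}

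\begin{remark}
By \eqref{fanbounds}, the mean number of rarefaction intervals per unit length is finite if and only if $\int_0^1h(j)^2j^{-1-\alpha}\,dj<\infty$. On the critical line $2\chi=\alpha$, so this integral diverges logarithmically if $h(r)$ is of exact order $r^\chi$. Counting these intervals in mean is therefore unlikely to be enough. The situation resembles that of the points of increase of Brownian motion, and the argument by positive association of Peres \cite{peres} may apply. It would require a finer estimate of $h$ than Proposition \ref{persist}.
\end{remark}

\end{document}
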